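# Extremal manifolds and their osculating subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kleinbock proved that a manifold which is nondegenerate in an extremal affine subspace of $\mathbb R^n$ is extremal. We remove the nondegeneracy assumption and determine exactly how much smoothness is needed in its place. For any $C^r$ map into $\mathbb R^n$ and any $l<r$, the Diophantine exponent of almost every point lies between $\max(n,w)$ and $\max\big(n,\frac{rw+l}{r-l}\big)$, where $w$ is the exponent of the matrix defining the $l$-th osculating subspace at that point. Every value in this interval occurs, in all possible dimensions. In particular, a $C^\infty$ manifold is extremal if and only if almost all of its osculating subspaces are, and this fails for every finite order of smoothness. We also prove multiplicative and Groshev type versions. The proofs are elementary.

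## 1. Introduction

Points $\mathbf y\in\mathbb R^n$ are rows, and $\mathbf y\mathbf q=\sum y_iq_i$. We write $\|\cdot\|$ for the supremum norm, $\langle\cdot\rangle$ for the distance to the nearest integer vector, and $|\cdot|$ for Lebesgue outer measure. The letter $U$ stands for an open subset of $\mathbb R^d$. For real $r>1$, a map is $C^r$ if it has continuous derivatives up to order $\lfloor r\rfloor$ and, when $r\notin\mathbb N$, those of order $\lfloor r\rfloor$ are locally Hölder with exponent $r-\lfloor r\rfloor$.

The *Diophantine exponent* $\omega(A)$ of a real matrix $A$ is the supremum of those $v$ for which $\langle A\mathbf q\rangle\le\|\mathbf q\|^{-v}$ has infinitely many integer solutions. Dirichlet's theorem gives $\omega(\mathbf y)\ge n$ for $\mathbf y\in\mathbb R^n$. A map $\mathbf f:U\to\mathbb R^n$, or the manifold it parametrizes, is *extremal* if $\omega(\mathbf f(\mathbf x))=n$ for a.e. $\mathbf x$.

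The *$l$-th osculating subspace* of $\mathbf f$ at $\mathbf x$ is
$$\mathcal L^l_{\mathbf x}=\mathbf f(\mathbf x)+\operatorname{Span}\{\partial^\beta\mathbf f(\mathbf x):1\le|\beta|\le l\}.$$
The map is *nondegenerate in* an affine subspace $\mathcal L$ if $\mathbf f(U)\subset\mathcal L$ and, for a.e. $\mathbf x$, one has $\mathcal L^l_{\mathbf x}=\mathcal L$ for some $l$. Kleinbock and Margulis [KM] settled a conjecture of Sprindžuk by showing that maps nondegenerate in $\mathbb R^n$ are extremal. Kleinbock extended this to proper subspaces, first for extremality and then for exponents.

**Theorem 1.1** ([K1, Theorem 1.2], [K2, Theorem 0.3]). *If $\mathbf f$ is nondegenerate in $\mathcal L$, then $\omega(\mathbf f(\mathbf x))=\inf_{\mathbf y\in\mathcal L}\omega(\mathbf y)$ for a.e. $\mathbf x$. In particular, $\mathbf f$ is extremal if and only if $\mathcal L$ is.*

For $\mathbf v=(p,\mathbf q)\in\mathbb Z\times\mathbb Z^n$, let $\|\mathbf v\|_{\mathcal L}$ be the size of $\mathbf y\mapsto p+\mathbf y\mathbf q$ in any fixed norm on the affine functions on $\mathcal L$. Let $w(\mathcal L)$ be the supremum of the real $v$ for which $\|\mathbf v\|_{\mathcal L}\le\|\mathbf q\|^{-v}$ has solutions with arbitrarily large $\|\mathbf q\|$. Thus $w(\mathbb R^n)=-1$. If $s=\dim\mathcal L<n$ and $\mathcal L$ is parametrized by
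$$\mathbf z\mapsto(\mathbf z,\tilde{\mathbf z}A),\qquad \tilde{\mathbf z}=(1,\mathbf z),\tag{1.1}$$
with an $(s+1)\times(n-s)$ matrix $A$, then $w(\mathcal L)=\omega(A)\ge\frac{n-s}{s+1}$. From the definitions,
$$\omega(\mathbf y)\ge\max\big(n,w(\mathcal L)\big)\quad\text{for all }\mathbf y\in\mathcal L.\tag{1.2}$$

Huang [H] answered a question from [K1] by proving that $\mathcal L$ is extremal exactly when $w(\mathcal L)\le n$. He reports that D. Simmons also had an unpublished proof. Theorem 1.1 has been extended to wide classes of measures in [K2] and [DFSU], following [KLW].

These results concern one fixed subspace. The osculating subspaces of a smooth map, however, can be proper and vary from point to point over a set of positive measure. An example is a strictly convex $C^\infty$ plane curve whose curvature vanishes on a Cantor set of positive measure. Smooth maps also need not be *good* in the sense required by the method of [K1]; see Example 3.4 there. Our main result assumes nothing but smoothness.

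**Theorem 1.2.** *Let $l\in\mathbb N$ and $r>l$, and let $\mathbf f:U\to\mathbb R^n$ be any $C^r$ map. For a.e. $\mathbf x\in U$, with $w=w(\mathcal L^l_{\mathbf x})$, one has*
$$\max(n,w)\ \le\ \omega(\mathbf f(\mathbf x))\ \le\ \max\Big(n,\frac{rw+l}{r-l}\Big).\tag{1.3}$$

There is no further relation between the two exponents.

**Theorem 1.3.** *Let $d,l,s,n\in\mathbb N$ and real numbers $r,w$ satisfy*
$$d+l-1\le s<\min\Big(n,\tbinom{d+l}{l}\Big),\qquad r>l,\qquad w\ge\frac{n-s}{s+1}.\tag{1.4}$$
*Let $v$ be any number in the closed interval given by (1.3). Then there are a $C^r$ embedding $\mathbf f:(0,1)^d\to\mathbb R^n$ and a set of positive measure on which*
$$\dim\mathcal L^l_{\mathbf x}=s,\qquad \mathcal L^{\lfloor r\rfloor}_{\mathbf x}=\mathcal L^l_{\mathbf x},\qquad w(\mathcal L^l_{\mathbf x})=w,\qquad\omega(\mathbf f(\mathbf x))=v.$$

One naturally applies (1.3) with the smallest $l$ that produces a given subspace. For that $l$, the range (1.4) covers every proper osculating subspace of finite exponent which an immersion can have, outside a null set of points (see Lemma 3.3).

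Suppose, for instance, that $w(\mathcal L^l_{\mathbf x})\le w$ almost everywhere, where $0<w<n$. Then $\mathbf f$ is extremal as soon as
$$r\ge\frac{l(n+1)}{n-w},$$
and throughout the range (1.4) this threshold cannot be lowered at the points satisfying the hypothesis. For $d$-dimensional manifolds whose tangent spaces have the generic exponent $\frac{n-d}{d+1}$, the threshold is $r=1+\frac1d$.

At the other end of the scale, let $\mathbf f$ be $C^\infty$ and put $\mathcal L_{\mathbf x}=\bigcup_l\mathcal L^l_{\mathbf x}$.

**Corollary 1.4.** *For any $C^\infty$ map $\mathbf f:U\to\mathbb R^n$ and a.e. $\mathbf x$,*
$$\omega(\mathbf f(\mathbf x))=\max\big(n,w(\mathcal L_{\mathbf x})\big)=\inf_{\mathbf y\in\mathcal L_{\mathbf x}}\omega(\mathbf y).$$
*In particular, $\mathbf f$ is extremal if and only if $\mathcal L_{\mathbf x}$ is extremal for a.e. $\mathbf x$.*

Example 4.3 shows that the last assertion fails in every class $C^r$ with $r$ finite.

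There is a parallel multiplicative result. Put $|q|_+=\max(1,|q|)$ and $\Pi_+(\mathbf q)=\prod|q_i|_+$. Define $\omega^\times(\mathbf y)$ and $w^\times(\mathcal L)$ by replacing $\|\mathbf q\|^{-v}$ with $\Pi_+(\mathbf q)^{-v/n}$ above. A map is *strongly extremal* if $\omega^\times(\mathbf f(\mathbf x))=n$ almost everywhere. For nondegenerate maps, this property is inherited from $\mathcal L$ by [K1, Theorem 1.4]. Zhang [Z] treated the exponent $\omega^\times$ for hyperplanes.

Let $\kappa(\mathcal L)$ be the least number of nonzero coordinates of a nonzero vector normal to $\mathcal L$, with $\kappa(\mathbb R^n)=n$. For a proper subspace of dimension $s$ one has $\kappa\le s+1$, with equality in general position.

**Theorem 1.5.** *Let $\mathbf f,l,r$ be as in Theorem 1.2. For a.e. $\mathbf x$, with $w=w^\times(\mathcal L^l_{\mathbf x})$ and $\kappa=\kappa(\mathcal L^l_{\mathbf x})$, one has*
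$$\max(n,w)\le\omega^\times(\mathbf f(\mathbf x))\le\max\Big(n,\frac{rw+ln/\kappa}{r-l}\Big).\tag{1.5}$$
*Corollary 1.4 holds for $\omega^\times$, $w^\times$ and strong extremality. Theorem 1.3 holds for $\omega^\times$, $w^\times$ and the interval (1.5), with $\kappa=s+1$.*

The same threshold governs the convergence half of the Khintchine–Groshev theorem. That theorem is due to [Be] and [BKM] for manifolds nondegenerate in $\mathbb R^n$; see [G] for affine subspaces.

**Theorem 1.6.** *Let $\mathbf f,l,r,w$ be as in Theorem 1.2, and let $\psi>0$ be non-increasing with $\sum k^{n-1}\psi(k)<\infty$. For a.e. $\mathbf x$ at which $\frac{rw+l}{r-l}<n$, the inequality $\langle\mathbf f(\mathbf x)\mathbf q\rangle\le\psi(\|\mathbf q\|)$ has finitely many solutions. For any parameters in (1.4) with $\frac{rw+l}{r-l}=n$, this conclusion fails for some $\mathbf f$ and $\psi$.*

We do not use the space of lattices. In §2 we show that the small values of integer affine forms at a well approximable point have large gaps. In §3 we deduce that, almost everywhere, the rational hyperplanes which realize the exponent are nearly osculating. In §4 we construct manifolds that cross rational hyperplanes in a sawtooth pattern, which proves Theorem 1.3. Theorem 1.5 is proved in §5, and §6 lists extensions and open questions.

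## 2. Diophantine approximation and gaps

In this section and the next, $H(\mathbf q)$ denotes either $\|\mathbf q\|$ or $\Pi_+(\mathbf q)^{1/n}$, and $\omega_H$ is the corresponding exponent $\omega$ or $\omega^\times$. For $\mathbf t\in[0,\infty)^n$ let $\Omega_{\mathbf t}=\prod[-e^{t_i},e^{t_i}]$. Put $h=\max t_i$ for the first choice of $H$, and $h=\frac1n\sum t_i$ for the second. In both cases, for nonzero integer $\mathbf q$,
$$\|\mathbf q\|^{1/n}\le H(\mathbf q)\le\|\mathbf q\|,\qquad \sum t_i\le nh,\qquad H(\mathbf q)\le e^h\ \text{ if }\mathbf q\in\Omega_{\mathbf t}.\tag{2.1}$$

For $\mathbf y\in\mathbb R^n$ and $\Omega\subset\mathbb R^n$ put
$$\mathcal V(\mathbf y,\Omega)=\{|p+\mathbf y\mathbf q|:p\in\mathbb Z,\ \mathbf q\in\Omega\cap\mathbb Z^n\}.$$
An interval disjoint from this set will be called a *gap* for $(\mathbf y,\Omega)$.

**Lemma 2.1.** *Let $\Omega,\Omega'$ be symmetric convex sets and let $m,K\ge2$ be integers. Suppose that $mK\Omega$ is covered by fewer than $K^m$ translates of $\frac12\Omega'$. If $\mathcal V(\mathbf y,\Omega)$ contains positive numbers $\xi_1,\dots,\xi_m$ with $\xi_{i+1}\ge K\xi_i$, then $\mathcal V(\mathbf y,\Omega')$ meets $(0,K\xi_m)$.*

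*Proof.* Write $\xi_i=|p_i+\mathbf y\mathbf q_i|$ with $\mathbf q_i\in\Omega$. The sums $\sum a_i\mathbf q_i$ with digits $0\le a_i<K$ lie in $mK\Omega$, so two different strings of digits give sums in the same translate. Subtracting them yields $(p,\mathbf q)=\sum e_i(p_i,\mathbf q_i)$ with $\mathbf q\in\Omega'$ and integers $|e_i|\le K-1$, not all zero.

Let $j$ be the largest index with $e_j\ne0$. In absolute value, the $j$-th term contributes between $\xi_j$ and $(K-1)\xi_j$ to $p+\mathbf y\mathbf q$. The earlier terms contribute less than $(K-1)\xi_j(K^{-1}+K^{-2}+\cdots)=\xi_j$. ∎

**Lemma 2.2.** *Let $\omega=\omega_H(\mathbf y)$ be finite, and assume one of the following:*

- [2.2-i] *$\omega>n$ and $\Omega=\Omega_{\mathbf t}$;*
- [2.2-ii] *$H=\|\cdot\|$, $\mathbf t=(h,\dots,h)$ and $\Omega=\{\mathbf q\in\Omega_{\mathbf t}:|\mathbf u\mathbf q|\le2e^{(1-\eta)h}\}$, where $\mathbf u\ne0$ and $\eta>0$ are fixed.*

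*Then for each $\varepsilon>0$ there is a rational $c\in(0,\varepsilon)$ with the following property. Whenever $h$ is large enough, there is an integer $k\in[(\omega-\varepsilon)h,(\omega-c)h]$ such that $(e^{-k},e^{-k+ch}]$ is a gap for $(\mathbf y,\Omega)$.*

*Proof.* We may assume that $\varepsilon$ is rational, that $3\varepsilon<1$, and, in the second case, that $3\varepsilon<\eta$. Put $n'=n$ in the first case and $n'=n-\frac12$ in the second. Since $n'<\omega$, we can fix $m\in\mathbb N$ with $\omega(m-n'-2)>n'(m+1)$. Define
$$\sigma=\frac{\varepsilon}{m+1},\qquad c=\frac\sigma m,\qquad\theta=\frac{(m-n'-2)\sigma}{n'}.$$
Then $0<\theta<2\varepsilon$ and $\omega\theta>\varepsilon$.

For large $h$, the integers $k_i=\lfloor(\omega-i\sigma)h\rfloor$, $1\le i\le m$, lie in the required range. Suppose that none of them gives a gap. Choose $\xi_i\in\mathcal V(\mathbf y,\Omega)\cap(e^{-k_i},e^{-k_i+ch}]$. Then $\xi_{i+1}\ge K\xi_i$ for $K=\lfloor e^{(\sigma-c)h-1}\rfloor$, and $K^m\gg e^{(m-1)\sigma h}$.

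Take $\Omega'=\Omega_{(1-\theta)\mathbf t}$. In the first case, $mK\Omega$ is covered by
$$\prod_i\lceil2mKe^{\theta t_i}\rceil\ll e^{n(\sigma+\theta)h}$$
translates of $\frac12\Omega'$. In the second case, $mK\Omega$ has diameter $O(e^{(1+\sigma)h})$ and lies in a slab of thickness $O(e^{(1-\theta)h})$, because $\sigma+\theta<\eta$. Hence $O(e^{(n-1)(\sigma+\theta)h})$ translates suffice. In either case the number is $O(e^{n'(\sigma+\theta)h})=O(e^{(m-2)\sigma h})$, which is less than $K^m$ for large $h$.

Lemma 2.1 now gives $(p,\mathbf q)$ with $\mathbf q\in\Omega'$ and
$$0<|p+\mathbf y\mathbf q|<K\xi_m\le e^{-(\omega-\varepsilon)h}.\tag{2.2}$$
In particular $\mathbf q\neq0$. Since $H(\mathbf q)\le e^{(1-\theta)h}$, we have $|p+\mathbf y\mathbf q|\le H(\mathbf q)^{-\omega'}$ with $\omega'=\frac{\omega-\varepsilon}{1-\theta}>\omega$. This inequality has only finitely many solutions, so (2.2) bounds $h$. ∎

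For points of infinite exponent a cruder statement is enough.

**Lemma 2.3.** *Let $\mathbf y\in\mathbb R^n$ and $M\in\mathbb N$. For every large integer $h$ there is an integer $k\in[Mh,(M+4n+2)h]$ such that $(e^{-k},e^{-k+h}]$ is a gap for $(\mathbf y,[-e^h,e^h]^n)$.*

*Proof.* Take $m=2n+1$, $K=\lfloor e^h\rfloor$, $k_i=(M+2m+2-2i)h$ and $\Omega'=[-\frac12,\frac12]^n$. The covering in Lemma 2.1 needs $O(e^{2nh})=o(K^m)$ translates. If no $k_i$ gave a gap, $\mathcal V(\mathbf y,\Omega')$ would meet $(0,e^{-Mh})$. But this set consists of integers. ∎

## 3. Extremality criteria for $C^r$ maps

Fix a $C^r$ map $\mathbf f:U\to\mathbb R^n$. It suffices to prove our statements on an arbitrary closed cube $S\subset U$ with sides parallel to the axes. For $\mathbf v=(p,\mathbf q)$ put $F_{\mathbf v}=p+\mathbf f\mathbf q$. Balls $B(\mathbf x,\rho)$ are closed and Euclidean.

We use the standard sublevel set estimate for polynomials (see [KM, §3]). There are $C_0,\alpha>0$, depending only on $d$ and $r$, such that
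$$\big|\{\mathbf x\in B:|P(\mathbf x)|\le\varepsilon\sup\nolimits_B|P|\}\big|\le C_0\varepsilon^\alpha|B|\tag{3.1}$$
for every nonzero polynomial $P$ of degree less than $r$, every ball $B$ and every $\varepsilon>0$.

The argument for part (b) below is in the tradition of Sprindžuk's essential domains [Sp]. Similar stopping radii are used in [KM] and [BV].

**Lemma 3.1.** *There are $C,\rho_0>0$ such that the following holds whenever $0<a<b$, $Q\ge1$ and $\rho=(a/Q)^{1/r}\le\rho_0$.*

(a) *If $\mathbf x\in S$, $\|\mathbf q\|\le Q$ and $|F_{\mathbf v}|\le b$ on $B(\mathbf x,\rho)$, then*
$$|\partial^\beta F_{\mathbf v}(\mathbf x)|\le C\,\frac ba\;a^{1-|\beta|/r}Q^{|\beta|/r}\quad\text{for }|\beta|<r.\tag{3.2}$$

(b) *Let $X\subset S$. Suppose that for every $\mathbf x\in X$ there is $\mathbf v$ with $\|\mathbf q\|\le Q$ such that*

- [3.1-i] *$|F_{\mathbf v}(\mathbf x)|\le a$ and $\sup_{B(\mathbf x,\rho)}|F_{\mathbf v}|>b$;*
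- [3.1-ii] *$|F_{\mathbf v}|$ takes no value in $(a,b]$ on $X\cap B(\mathbf x,\rho)$.*

*Then $|X|\le C(a/b)^\alpha$.*

*Proof.* Choose $\rho_0$ so that the closed $\rho_0$-neighborhood of $S$ lies in $U$. Let $P$ be the Taylor polynomial of $F_{\mathbf v}$ at $\mathbf x$ of degree $\lceil r\rceil-1$. On $B(\mathbf x,\rho)$ we have $|F_{\mathbf v}-P|\le C_1Q\rho^r=C_1a$.

In (a) this gives $|P|\ll b$ on the ball. Rescaling to the unit ball, we get $|\partial^\beta P(\mathbf x)|\ll b\rho^{-|\beta|}$, which is (3.2).

In (b) we may assume $b\ge2C_1a$, since otherwise it is enough to enlarge $C$. By [3.1-i] and continuity, there is a ball $B_{\mathbf x}\subset B(\mathbf x,\rho)$ centered at $\mathbf x$ on which the maximum of $|F_{\mathbf v}|$ is exactly $b$. By [3.1-ii], $|F_{\mathbf v}|\le a$ on $X\cap B_{\mathbf x}$. Thus $\sup_{B_{\mathbf x}}|P|\ge b/2$, while $|P|\le(1+C_1)a$ on $X\cap B_{\mathbf x}$. By (3.1),
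$$|X\cap B_{\mathbf x}|\ll(a/b)^\alpha|B_{\mathbf x}|.$$
Besicovitch's theorem gives a subfamily of these balls which covers $X$ with bounded multiplicity. Summing over it proves (b). ∎

Call a sequence of integer vectors $(p,\mathbf q)$ with $\|\mathbf q\|\to\infty$ *optimal* for $\mathbf y$ if, for each $v<\omega_H(\mathbf y)$, all but finitely many of its terms satisfy $|p+\mathbf y\mathbf q|\le H(\mathbf q)^{-v}$. Such sequences always exist.

**Theorem 3.2.** *For a.e. $\mathbf x$ with $\omega=\omega_H(\mathbf f(\mathbf x))>n$, the following holds. If $0<v<\omega$, then all but finitely many terms $\mathbf v$ of any optimal sequence for $\mathbf f(\mathbf x)$ satisfy*
$$|\partial^\beta F_{\mathbf v}(\mathbf x)|\le H(\mathbf q)^{-v(1-|\beta|/r)}\,\|\mathbf q\|^{|\beta|/r}\quad\text{for all }|\beta|<r.\tag{3.3}$$

*Proof.* For rational $c>0$, $\mathbf t\in\mathbb Z_{\ge0}^n$ and an integer $0\le k\le h^2$, put
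$$a=e^{-k},\qquad b=e^{-k+ch},\qquad Q=e^{\|\mathbf t\|}.\tag{3.4}$$
Then $\rho\le Q^{-1/r}\le\rho_0$ when $h$ is large. Let $X(c,\mathbf t,k)$ be the set of $\mathbf x\in S$ such that $(a,b]$ is a gap for $(\mathbf f(\mathbf x),\Omega_{\mathbf t})$ and some $\mathbf v$ with $\mathbf q\in\Omega_{\mathbf t}$ satisfies [3.1-i].

Condition [3.1-ii] holds because every point of this set has the gap. Hence $|X(c,\mathbf t,k)|\le Ce^{-\alpha ch}$, and these bounds are summable over $(\mathbf t,k)$. By the Borel–Cantelli lemma, a.e. $\mathbf x$ lies, for each $c$, in only finitely many of the sets. Fix such an $\mathbf x$ with $\omega>n$, and let $\mathbf v$ run through an optimal sequence.

Suppose first that $\omega<\infty$. Put $t_i=\lceil\log|q_i|_+\rceil$, so that $e^h\asymp H(\mathbf q)$ and $Q\asymp\|\mathbf q\|$. Given a small $\varepsilon>0$, take $c$ and $k$ from Lemma 2.2. By optimality, eventually $|F_{\mathbf v}(\mathbf x)|\le e^{-(\omega-c)h}\le a$. Since eventually $\mathbf x\notin X(c,\mathbf t,k)$, we have $|F_{\mathbf v}|\le b$ on $B(\mathbf x,\rho)$. Then (3.2) gives
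$$|\partial^\beta F_{\mathbf v}(\mathbf x)|\ll H(\mathbf q)^{\varepsilon-(\omega-\varepsilon)(1-|\beta|/r)}\|\mathbf q\|^{|\beta|/r}.\tag{3.5}$$
The finitely many numbers $1-|\beta|/r$ are positive, so (3.3) follows if $\varepsilon$ is small enough.

If $\omega=\infty$, take $h=\lceil\log\|\mathbf q\|\rceil$, $\mathbf t=(h,\dots,h)$, $c=1$, and $k$ from Lemma 2.3. By (2.1) and optimality, eventually $|F_{\mathbf v}(\mathbf x)|\le e^{-(M+4n+2)h}\le a$. The same reasoning gives
$$|\partial^\beta F_{\mathbf v}(\mathbf x)|\ll\|\mathbf q\|^{1-M(1-|\beta|/r)}\|\mathbf q\|^{|\beta|/r},$$
and (3.3) follows if $M$ is large enough. ∎

For $\mathcal L=\mathcal L^l_{\mathbf x}$ we may use the norm $\|\mathbf v\|_{\mathcal L}=\max_{|\beta|\le l}|\partial^\beta F_{\mathbf v}(\mathbf x)|$. The right side of (3.3) increases with $|\beta|$, so (3.3) implies
$$\|\mathbf v\|_{\mathcal L}\le H(\mathbf q)^{-v(1-l/r)}\|\mathbf q\|^{l/r}.\tag{3.6}$$

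*Proof of Theorem 1.2.* The lower bound is (1.2). Suppose that $\omega(\mathbf f(\mathbf x))>n$ and that $\mathbf x$ is as in Theorem 3.2 with $H=\|\cdot\|$. By (3.6), every positive $v<\omega(\mathbf f(\mathbf x))$ satisfies $w\ge v(1-l/r)-l/r$. This is the upper bound. ∎

*Proof of Corollary 1.4.* For a.e. $\mathbf x$, (1.3) holds for all integers $r>l\ge1$ at once. Choose $l$ with $\mathcal L^l_{\mathbf x}=\mathcal L_{\mathbf x}$ and let $r\to\infty$. This gives the first equality, and (1.2) gives the second. Applied to an affine parametrization of $\mathcal L$, the first equality shows that $\mathcal L$ is extremal exactly when $w(\mathcal L)\le n$. The last assertion follows. ∎

We record a standard geometric fact, with $\mathcal L^0_{\mathbf x}=\{\mathbf f(\mathbf x)\}$.

**Lemma 3.3.** *Let $0\le j<l<r$. At almost every point where $\mathcal L^j_{\mathbf x}=\mathcal L^{j+1}_{\mathbf x}$, one has $\mathcal L^l_{\mathbf x}=\mathcal L^j_{\mathbf x}$.*

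*Proof.* By induction it suffices to take $l=j+2$. Split the set into finitely many pieces, on each of which fixed derivatives $\zeta_1,\dots,\zeta_k$ of orders between $1$ and $j$ form a basis of the linear part of $\mathcal L^j_{\mathbf x}$.

For $|\beta|=j+1$, the $C^1$ function $\zeta_1\wedge\dots\wedge\zeta_k\wedge\partial^\beta\mathbf f$ vanishes on the piece. Its partial derivatives therefore vanish almost everywhere on the piece. There, the terms in which some $\zeta_\nu$ is differentiated are zero, being products of $k+1$ vectors from a $k$-dimensional space. Hence $\zeta_1\wedge\dots\wedge\zeta_k\wedge\partial_i\partial^\beta\mathbf f=0$. ∎

Thus, for an immersion, $d+l-1\le\dim\mathcal L^l_{\mathbf x}<\binom{d+l}{l}$ at almost every point where $\mathcal L^l_{\mathbf x}\ne\mathcal L^{l-1}_{\mathbf x}$. This explains the range (1.4).

*Proof of the first part of Theorem 1.6.* By Lemma 3.3, at almost every point where $d\mathbf f=0$ the subspace $\mathcal L^l_{\mathbf x}$ is a point. Then $w\ge n$, contrary to the hypothesis. So we may fix $i$ and consider $\mathbf x\in S$ with $\partial_i\mathbf f(\mathbf x)\ne0$. By Theorem 1.2 we may also assume $\omega(\mathbf f(\mathbf x))=n$.

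Put $\tau=\min(1,r-1)$ and $\eta=\tau/(4r)$. As in [BKM], we separate the solutions according to the size of a derivative.

First consider those with $|\partial_i\mathbf f(\mathbf x)\mathbf q|>\|\mathbf q\|^{1-\eta}$. Fix a large $\mathbf q$, and cut each segment of $S$ in the $i$-th direction into intervals $J$ of length $\asymp\|\mathbf q\|^{-1/2}$. On $J$, the function $\partial_i\mathbf f\mathbf q$ varies by $O(\|\mathbf q\|^{1-\tau/2})=o(\|\mathbf q\|^{1-\eta})$.

If its absolute value equals $\Delta>\|\mathbf q\|^{1-\eta}$ somewhere on $J$, then $\mathbf f\mathbf q$ is monotone on $J$, with slope $\asymp\Delta$ in absolute value, and $\Delta|J|\gg1$. So $\langle\mathbf f\mathbf q\rangle\le\psi(\|\mathbf q\|)$ on a part of $J$ of measure $O(\psi(\|\mathbf q\|)|J|)$. Since $\sum_{\mathbf q}\psi(\|\mathbf q\|)<\infty$, Fubini's theorem and the Borel–Cantelli lemma show that a.e. $\mathbf x$ has finitely many solutions of this kind.

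Monotonicity gives $k^n\psi(k)\to0$. It therefore remains to exclude infinitely many $\mathbf v$ with
$$|F_{\mathbf v}(\mathbf x)|\le\|\mathbf q\|^{-n},\qquad|\partial_iF_{\mathbf v}(\mathbf x)|\le\|\mathbf q\|^{1-\eta}.\tag{3.7}$$
Use (3.4) with $\mathbf t=(h,\dots,h)$, and let $\Omega(\mathbf x)$ be the set in [2.2-ii] with $\mathbf u=\partial_i\mathbf f(\mathbf x)$. Let $X'(c,h,k)$ consist of the $\mathbf x\in S$ such that $(a,b]$ is a gap for $(\mathbf f(\mathbf x),\Omega(\mathbf x))$ and [3.1-i] holds for some $\mathbf v$ with $\|\mathbf q\|\le e^h$ and $|\partial_iF_{\mathbf v}(\mathbf x)|\le e^{(1-\eta)h}$.

On $B(\mathbf x,\rho)$, the function $\partial_iF_{\mathbf v}$ varies by $O(e^h\rho^\tau)=O(e^{(1-4\eta)h})$. So for large $h$ we have $\mathbf q\in\Omega(\mathbf x')$ for every $\mathbf x'$ in this ball, and [3.1-ii] holds. As before, a.e. $\mathbf x$ lies in finitely many of the sets $X'(c,h,k)$ for each rational $c$.

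Suppose that such an $\mathbf x$ admits infinitely many solutions of (3.7). Take $h=\lceil\log\|\mathbf q\|\rceil$ and apply the case [2.2-ii] of Lemma 2.2. The proof of (3.5) then applies with $\omega=n$ and $H=\|\cdot\|$. Letting $\varepsilon\to0$ gives $w\ge n(1-l/r)-l/r$, contrary to the hypothesis. ∎

## 4. Maps with prescribed exponents

Fix $d,l,s,n,r$ as in (1.4), and put $N=s+1\ge2$ and $m=n-s$. Fix also $w_0\ge1/N$, and define
$$v_0=\frac{rw_0+l}{r-l},\qquad\vartheta(k)=k^{-w_0}(\log k)^{-4},\qquad\delta_q=q^{-1-w_0}(\log q)^{-3}.$$
Choose $k_0\ge3$ with $\sum_{k\ge k_0}(2\vartheta(k))^N<1$. The closed set
$$\mathcal D=\{\mathbf a\in\mathbb R^N:\langle k\mathbf a\rangle\ge\vartheta(k)\text{ for all }k\ge k_0\}$$
has positive measure. Its elements, viewed as columns, satisfy $\omega(\mathbf a)\le w_0$. Let $\mathcal D^*\subset\mathcal D$ be the support of Lebesgue measure restricted to $\mathcal D$, so that $|\mathcal D\smallsetminus\mathcal D^*|=0$.

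We first show that a displacement of size $\delta_q$ moves many rational points with denominator $q$ into $\mathcal D^*$.

**Lemma 4.1.** *There are an infinite set $\mathcal P$ of primes and a set $\mathcal C\subset\mathbb R^N$ of full measure such that, for every $\mathbf c\in\mathcal C$ and every cube $R$ with rational vertices,*
$$\lim_{q\to\infty,\ q\in\mathcal P}q^{-N}\#\{\mathbf p\in\mathbb Z^N\cap qR:\mathbf p/q+\delta_q\mathbf c\notin\mathcal D^*\}=|R\smallsetminus\mathcal D|.\tag{4.1}$$

*Proof.* There are countably many pairs $(\mathbf p,q)$, so after discarding a null set of $\mathbf c$ we may replace $\mathcal D^*$ with $\mathcal D$.

Fix a closed cube $\Gamma\not\ni0$ and a large prime $q$. Choose $\mathbf c\in\Gamma$ and $\mathbf p$ modulo $q$ uniformly and independently. For $k\ge k_0$, let $E_k$ be the event $\langle k\mathbf p/q+k\delta_q\mathbf c\rangle<\vartheta(k)$. The point $k\mathbf p/q$ is uniformly distributed on $g\mathbb Z^N/\mathbb Z^N$, where $g=1$ if $q\mid k$ and $g=1/q$ otherwise. There are three cases.

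- If $k<q$, then $\operatorname{Prob}(E_k)\le(2\vartheta(k)+1/q)^N$.
- Suppose that $k\ge q$ and $k\delta_q\|\mathbf c\|\le g/2$ throughout $\Gamma$. The distance from $k\delta_q\mathbf c$ to $g\mathbb Z^N$ is then $k\delta_q\|\mathbf c\|$. For large $q$ this exceeds $\vartheta(k)$, since $\vartheta(k)/k\le\delta_q/\log q$. So $E_k$ is empty.
- In the remaining case $k\delta_q\gg_\Gamma g$. The sum $k\mathbf p/q+k\delta_q\mathbf c$ then has density $O_\Gamma(1)$ on the torus, and $\operatorname{Prob}(E_k)\ll_\Gamma\vartheta(k)^N$.

Consequently, for any $k_1\ge k_0$,
$$\operatorname{Prob}\Big(\bigcup_{k>k_1}E_k\Big)\ll_\Gamma q^{1-N}+\sum_{k>k_1}\vartheta(k)^N.\tag{4.2}$$

The set defined by only the conditions $k_0\le k\le k_1$ has null boundary. So the analogue of (4.1) for that set holds for every $\mathbf c$, by convergence of Riemann sums. Each residue class modulo $q$ occurs $O_R(1)$ times in $qR$. Hence (4.2), with $k_1\to\infty$, shows that (4.1) holds along all primes in the sense of $L^1(\Gamma)$.

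Countably many cubes $\Gamma$ cover $\mathbb R^N\smallsetminus\{0\}$, and there are countably many $R$. A diagonal subsequence gives convergence almost everywhere for all of them. ∎

By (1.4), we can choose $N$ monomials in $x_1,\dots,x_d$ of degree at most $l$ which include
$$1,\ x_1,\dots,x_d,\ x_1^2,\dots,x_1^l.$$
Let $V$ be their span, and let $\phi_0,\dots,\phi_s$ be a basis of $V$ close to the monomial basis. Then $\phi_0>0$ on $[0,1]^d$, and $\mathbf g=(\phi_1,\dots,\phi_s)/\phi_0$ is an embedding of this cube.

For $\mathbf a\in\mathbb R^N$ write $P_{\mathbf a}=\sum a_i\phi_i$. For $z\in\mathbb R$ define $\mathbf c(z)$ by $P_{\mathbf c(z)}=(x_1-z)^l$. For fixed $z$, we have $\mathbf c(z)\in\mathcal C$ for almost every choice of basis. By Fubini's theorem we can fix the basis so that $\mathbf c(z)\in\mathcal C$ for a.e. $z$.

**Proposition 4.2.** *There are a $C^r$ function $\varphi$ on $\mathbb R^d$, a compact set $\mathcal K\subset(0,1)^d$ of positive measure, and a continuous map $\mathbf a:\mathcal K\to\mathcal D$ with nonvanishing coordinates, such that for every $\mathbf x\in\mathcal K$:*

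- [4.2-i] *$\varphi$ and $P_{\mathbf a(\mathbf x)}$ have the same derivatives at $\mathbf x$ of orders $0,\dots,\lfloor r\rfloor$;*
- [4.2-ii] *there are $(\mathbf p,q)\in\mathbb Z^N\times\mathbb N$ with $q$ arbitrarily large for which $\mathbf a=\mathbf a(\mathbf x)$ satisfies*
$$\|q\mathbf a-\mathbf p\|<q^{-w_0},\qquad|qP_{\mathbf a}(\mathbf x)-P_{\mathbf p}(\mathbf x)|<q^{-v_0}(\log q)^{-2}.\tag{4.3}$$

*Proof.* We construct $C^\infty$ functions $\varphi_j$ and finite families $\mathcal I_j$ of disjoint closed cubes with sides parallel to the axes. To each $I\in\mathcal I_j$ we attach a point $\mathbf a_I\in\mathcal D^*$, with $\varphi_j=P_{\mathbf a_I}$ on $I$, and a closed ball $W_I$ centered at $\mathbf a_I$.

Start with one cube $I\subset(0,1)^d$. Choose $\mathbf a_I$ and $W_I$ so that $W_I$ misses the coordinate hyperplanes, and put $\varphi_0=P_{\mathbf a_I}$.

At step $j\ge1$ put $\varepsilon=2^{-j}$. For a cube $J$, let $J^-$ be the concentric cube of volume $(1-\varepsilon)|J|$. Let $\chi_J$ be a smooth function, supported in the interior of $J$ and equal to $1$ on $J^-$, obtained by rescaling a function that depends only on $j$. We treat each $I\in\mathcal I_{j-1}$ as follows.

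*Choice of a rational point.* Every neighborhood of $\mathbf a_I$ meets $\mathcal D$ in positive measure. By the density theorem, there is a closed rational cube $R$ in the interior of $W_I$, as close to $\mathbf a_I$ as we wish, with $|R\smallsetminus\mathcal D|<\varepsilon|R|$.

Integrate (4.1), with $\mathbf c=\mathbf c(x_1)$, over $\mathbf x\in I^-$. By dominated convergence and averaging, for every large $q\in\mathcal P$ there is $\mathbf p\in\mathbb Z^N\cap qR$ such that
$$\mathbf p/q+\delta_q\mathbf c(x_1)\in\mathcal D^*\tag{4.4}$$
for all $\mathbf x\in I^-$ outside a set of measure less than $\varepsilon|I^-|$.

*The new function.* Put $\rho=q^{-(v_0+1)/r}$, so that $\delta_q=\rho^{r-l}(\log q)^{-3}$. Cut $I^-$ into equal cubes $J$ of side between $\rho/2$ and $\rho$. Keep those which contain a point satisfying (4.4), and let $z_J$ be the first coordinate of such a point. On $I$ define
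$$\varphi_j=\varphi_{j-1}+\chi_I\cdot(P_{\mathbf p/q}-P_{\mathbf a_I})+\delta_q\sum_J\chi_J\cdot(x_1-z_J)^l.\tag{4.5}$$
Outside the cubes of $\mathcal I_{j-1}$ put $\varphi_j=\varphi_{j-1}$. The family $\mathcal I_j$ consists of the cubes $J^-$ for the kept $J$, with
$$\mathbf a_{J^-}=\mathbf p/q+\delta_q\mathbf c(z_J)\in\mathcal D^*.$$
By (4.5), $\varphi_j=P_{\mathbf a_{J^-}}$ on $J^-$. The new cubes occupy a proportion at least $(1-\varepsilon)^3$ of $I$.

*Size of the corrections.* The first correction in (4.5) has arbitrarily small $C^r$ norm if $R$ is close enough to $\mathbf a_I$.

The summands of the second correction have disjoint supports. So its derivatives of order $i\le\lfloor r\rfloor+1$ are
$$O_j(\delta_q\rho^{l-i})=O_j\big(\rho^{r-i}(\log q)^{-3}\big).$$
With $\gamma=r-\lfloor r\rfloor$ one has $\min(\rho^\gamma,\rho^{\gamma-1}t)\le t^\gamma$ for $t>0$. Hence the $C^r$ norm of this correction is $O_j((\log q)^{-3})$. Choosing first $R$ and then $q\ge j$ for each of the finitely many $I$, we can ensure that $\|\varphi_j-\varphi_{j-1}\|_{C^r}\le2^{-j}$.

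*The new balls.* For $\mathbf a=\mathbf a_{J^-}$ and $\mathbf x\in J$ we have
$$\|q\mathbf a-\mathbf p\|\ll q^{-w_0}(\log q)^{-3},\qquad|qP_{\mathbf a}(\mathbf x)-P_{\mathbf p}(\mathbf x)|\le q\delta_q\rho^l=q^{-v_0}(\log q)^{-3}.$$
If $q$ is large, $\mathbf a_{J^-}$ lies in the interior of $W_I$ and satisfies (4.3) on $J$. Choose $W_{J^-}\subset W_I$, of diameter at most $2^{-j}$, so small that (4.3) holds for all $\mathbf a\in W_{J^-}$ and $\mathbf x\in J$. This completes the step.

Let $\varphi=\lim\varphi_j$ and $\mathcal K=\bigcap_j\bigcup_{I\in\mathcal I_j}I$. Then $\varphi$ is $C^r$, and $|\mathcal K|>0$ because $\prod(1-2^{-j})^3>0$. For $\mathbf x\in\mathcal K$, let $\mathbf a(\mathbf x)$ be the common point of the nested balls $W_I$ with $I\ni\mathbf x$. It depends continuously on $\mathbf x$. It is the limit of the points $\mathbf a_I$, so it lies in $\mathcal D$. Passing to the limit in $\partial^\beta\varphi_j(\mathbf x)=\partial^\beta P_{\mathbf a_I}(\mathbf x)$ gives [4.2-i], and [4.2-ii] holds by the choice of the balls. ∎

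Note that $\omega(\mathbf a(\mathbf x))=w_0$ on $\mathcal K$, by (4.3) and the definition of $\mathcal D$.

Let $Z$ be an $N\times(m-1)$ matrix with entries in $[0,1]$; it is empty if $m=1$. Define
$$\mathbf f=(\mathbf g,\ \varphi/\phi_0,\ \tilde{\mathbf g}Z):(0,1)^d\to\mathbb R^n.\tag{4.6}$$
This is a $C^r$ embedding. At $\mathbf x\in\mathcal K$ it agrees to order $\lfloor r\rfloor$ with $(\mathbf g,\tilde{\mathbf g}A)$, where $A$ is the constant matrix $A(\mathbf x)=(\mathbf a(\mathbf x)\ \ Z)$.

A nonzero element of $V$ cannot vanish at a point together with all its derivatives of order at most $l$. So the derivatives of $\mathbf g$ of orders $1,\dots,l$ span $\mathbb R^s$ everywhere. It follows that, for $\mathbf x\in\mathcal K$, both $\mathcal L^l_{\mathbf x}$ and $\mathcal L^{\lfloor r\rfloor}_{\mathbf x}$ equal the subspace (1.1) with matrix $A(\mathbf x)$.

Furthermore, the vectors $\mathbf v=(-\mathbf p,q,0)\in\mathbb Z^{n+1}$ given by [4.2-ii] satisfy
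$$\|\mathbf v\|\asymp q,\qquad|F_{\mathbf v}(\mathbf x)|\ll q^{-v_0}(\log q)^{-2}.\tag{4.7}$$

*Proof of Theorem 1.3.* Take $w_0=w\ge m/N$. For a nonzero $\mathbf q'\in\mathbb Z^{m-1}$ and a random $Z$, the point $Z\mathbf q'$ is uniformly distributed modulo $\mathbb Z^N$. Fix $\mathbf a$ and $u>m/N$. By the Borel–Cantelli lemma, for a.e. $Z$ the inequality
$$\langle q\mathbf a+Z\mathbf q'\rangle\le\|(q,\mathbf q')\|^{-u}$$
has finitely many solutions with $\mathbf q'\ne0$. By Fubini's theorem we can therefore fix $Z$ with $\omega(A(\mathbf x))=w$ for a.e. $\mathbf x\in\mathcal K$.

By (4.7), $\omega(\mathbf f(\mathbf x))\ge v_0$ on $\mathcal K$. Theorem 1.2 then gives $\omega(\mathbf f(\mathbf x))=\max(n,v_0)$ for a.e. $\mathbf x\in\mathcal K$. So the upper endpoint in (1.3) is attained.

As $r'$ increases from $r$ to $\infty$, the number $\frac{r'w+l}{r'-l}$ decreases continuously to $w$. Hence any admissible $v>\max(n,w)$ is obtained by running the construction with a suitable $r'\ge r$. For $v=\max(n,w)$, take the $C^\infty$ map $(\mathbf g,\tilde{\mathbf g}A)$ with one of the matrices $A$ of exponent $w$ just found, and apply Corollary 1.4. ∎

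When $v_0=n$, (4.7) also proves the second part of Theorem 1.6, with $\psi(k)=k^{-n}(\log2k)^{-3/2}$.

**Example 4.3.** Take $d=l=s=1$, $n=w=2$ and any integer $r\ge2$. The curve (4.6) is the graph of a $C^r$ function $\Phi$. Put $\mathcal K'=\mathbf g(\mathcal K)$. As in [K1, Example 3.4], a sum of bump functions on the complementary intervals gives a $C^\infty$ function $\Psi$ which vanishes to infinite order on $\mathcal K'$ and has $\Psi''\ne0$ almost everywhere else.

For distinct $\lambda$, the sets $\{\Phi''+\lambda\Psi''=0\}\smallsetminus\mathcal K'$ are disjoint up to null sets. So we can fix $\lambda$ for which this set is null. At almost every point of the graph of $\Phi+\lambda\Psi$, the osculating subspace of order $r$ is either $\mathbb R^2$ or a line with $w=2$, and hence is extremal. Yet the graph is not extremal: its points over $\mathcal K'$ have exponent at least $\frac{2r+1}{r-1}>2$.

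## 5. Multiplicative approximation

We now prove Theorem 1.5, taking $H=\Pi_+^{1/n}$. The lower bound in (1.5) follows from the definitions, as (1.2) did.

For the upper bound, let $\mathbf x$ be as in Theorem 3.2 and put $\mathcal L=\mathcal L^l_{\mathbf x}$. Along an optimal sequence, (3.6) gives $\|\mathbf v\|_{\mathcal L}=o(\|\mathbf q\|)$. Every limit point of $\mathbf q/\|\mathbf q\|$ is therefore normal to $\mathcal L$, and has at least $\kappa$ nonzero coordinates. By compactness, $\Pi_+(\mathbf q)\gg\|\mathbf q\|^\kappa$ along the sequence. Thus (3.6) yields
$$\|\mathbf v\|_{\mathcal L}\ll H(\mathbf q)^{-v(1-l/r)+ln/(\kappa r)},$$
which proves (1.5). The multiplicative form of Corollary 1.4 follows by letting $r\to\infty$, as before.

For sharpness we need a finer estimate for the additional coordinates in (4.6). Write $\mathbf v=(\mathbf p,q,\mathbf q')\in\mathbb Z^N\times\mathbb Z\times\mathbb Z^{m-1}$, where $\mathbf p=(p_0,\dots,p_s)$. Thus $\mathbf q=(p_1,\dots,p_s,q,\mathbf q')$.

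**Lemma 5.1.** *Let $\mathbf a\in\mathbb R^N$ have nonzero coordinates, and let $u>m/N$. For a.e. $Z$, the inequality*
$$\|\mathbf p+q\mathbf a+Z\mathbf q'\|\le\Pi_+(\mathbf q)^{-u/n}$$
*has finitely many solutions with $\mathbf q'\ne0$.*

*Proof.* Put $\sigma=uN/n>m/n$. Decreasing $u$, we may assume $\sigma<1$. For given $\mathbf v$, the set of such $Z$ has measure $O(\Pi_+(\mathbf q)^{-\sigma}\|\mathbf q'\|^{-N})$. It is empty unless $\|\mathbf p+q\mathbf a\|\le m\|\mathbf q'\|$.

Let $T=\|(q,\mathbf q')\|$. For $1\le i\le s$,
$$\sum_{p_i:\ |p_i+qa_i|\le m\|\mathbf q'\|}|p_i|_+^{-\sigma}\ll\|\mathbf q'\|\,T^{-\sigma}.$$
Indeed, if $|qa_i|\ge2m\|\mathbf q'\|$, then every term has $|p_i|\gg T$. Otherwise $T\asymp\|\mathbf q'\|$, and the sum is $O(\|\mathbf q'\|^{1-\sigma})$.

There are $O(\|\mathbf q'\|)$ choices of $p_0$. So the sum of all the measures is at most a constant times
$$\sum_{(q,\mathbf q')\ne0}T^{-s\sigma}\,\Pi_+(q,\mathbf q')^{-\sigma}\le\sum_{(q,\mathbf q')}\Pi_+(q,\mathbf q')^{-\sigma n/m}<\infty.$$
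The Borel–Cantelli lemma finishes the proof. ∎

Given $w\ge m/N$, run the construction of §4 with $w_0=wN/n$. This is allowed, since $w_0\ge m/n\ge1/N$. Let $A'$ consist of the last $s$ rows of $A(\mathbf x)$. Every minor of $A'$ is a nonzero polynomial in $Z$, because the coordinates of $\mathbf a(\mathbf x)$ are nonzero. By Fubini's theorem, we can fix $Z$ so that for a.e. $\mathbf x\in\mathcal K$ all these minors are nonzero and the conclusion of Lemma 5.1 holds for every $u>m/N$.

For such $\mathbf x$, the normal vectors to $\mathcal L=\mathcal L^l_{\mathbf x}$ are $(-A'\mathbf z,\mathbf z)$. If $\mathbf z$ has exactly $j\ge1$ nonzero coordinates, then $A'\mathbf z$ has at most $j-1$ zero coordinates. Hence $\kappa(\mathcal L)=s+1$.

Vectors with $\mathbf q'=0$, $|q|$ large and $\|\mathbf p+q\mathbf a(\mathbf x)\|$ bounded have $H(\mathbf q)\asymp|q|^{N/n}$. They contribute exactly $nw_0/N=w$ to $w^\times(\mathcal L)$. By Lemma 5.1, those with $\mathbf q'\ne0$ contribute at most $m/N$. So $w^\times(\mathcal L)=w$. Finally, (4.7) gives
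$$\omega^\times(\mathbf f(\mathbf x))\ge\frac nN\,v_0=\frac{rw+ln/(s+1)}{r-l}.$$
Thus the upper endpoint in (1.5) is attained almost everywhere on $\mathcal K$. The other values are obtained as in the proof of Theorem 1.3. This completes the proof of Theorem 1.5. ∎

## 6. Further generalizations and open questions

**6.1.** The loss in (1.3) comes from the motion of the osculating subspace. Theorem 1.1 has no such loss, even in finite smoothness, and our argument also recovers this. If $\mathbf f$ is nondegenerate in a fixed $\mathcal L$, then near almost every point the functions $F_{\mathbf v}$ themselves satisfy an estimate of the form (3.1), by [K1, Corollary 3.2]. Lemma 3.1(b) then holds with a constant radius $\rho$, and (3.2) is replaced by $\|\mathbf v\|_{\mathcal L}\ll b$.

**6.2.** The proof of Theorem 3.2 uses Lebesgue measure only through (3.1). So (1.3) and (1.5) hold for any locally finite Borel measure which satisfies the analogue of (3.1) on small balls centered in its support.

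**6.3.** We have proved that (1.5) is sharp only for subspaces in general position with respect to the coordinate axes, that is, for $\kappa=s+1$. We do not know the best bound for smaller $\kappa$. It would also be interesting to find the analogue of (1.3) for the exponent of simultaneous approximation and for systems of linear forms.
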